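\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\allowdisplaybreaks

\begin{document}
\title{Convergence to equilibrium of the nonlinear, spatially inhomogeneous quantum Boltzmann equation for the excitations of a Bose condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nonlinear Boltzmann equation for the quasiparticles of a condensed Bose gas in a three dimensional periodic box. The dispersion law and the transition amplitude are those of Bogoliubov, and no cutoff or symmetry is imposed. At zero momentum the equilibria are singular and the collision frequency vanishes. We prove that every Bose--Einstein equilibrium whose drift is below the speed of sound is asymptotically stable. Small measurable perturbations of size $|p|^{-1-a}$ at the origin, $0\le a<2$, give unique global nonnegative solutions. These converge to equilibrium like $t^{-(3-a)}$ in the energy norm, and this rate is optimal.
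\end{abstract}
{\bf Keywords:} quantum Boltzmann equation, Bogoliubov dispersion law, nonlinear stability, algebraic decay.

\section{Introduction}

Well below the condensation temperature, the thermal part of a dilute Bose gas consists of quasiparticles that interact by splitting and merging. If the condensate is uniform and at rest, their density $f(t,x,p)$ obeys, in suitable units (cf. \cite{KD,E,IG}),
\begin{align}
&\partial_tf+v(p)\cdot\nabla_xf=Q(f),\qquad x\in\TT^3=\RR^3/(2\pi\mathbb Z)^3,\quad p\in\RR^3\setminus\{0\},\label{eq}\\
&Q(f)(p)=\iint\big[\mathcal R(p,p_1,p_2)-\mathcal R(p_1,p,p_2)-\mathcal R(p_2,p_1,p)\big]dp_1dp_2,\nonumber\\
&\mathcal R(p_0,p_1,p_2)=\cM\,\delta(\omega_0-\omega_1-\omega_2)\,\delta(p_0-p_1-p_2)\big[f_1f_2-f_0(1+f_1+f_2)\big].\nonumber
\end{align}
A subscript $j$ means evaluation at $p_j$. The energy $\omega$ is given by the Bogoliubov law, and $v$ is the group velocity:
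\[
\omega(p)=|p|\sqrt{1+|p|^2},\qquad v=\nabla\omega .
\]
We write
\[
s=\min\{\omega,1\},\qquad W=1+\omega,
\]
and $A\approx B$ if $A/B$ lies between two positive constants. The transition probability $\cM(p_0,p_1,p_2)$ is a Borel function, symmetric in $p_1,p_2$. We assume that for some $\gamma\ge0$, on the resonant set,
\begin{equation}\label{H}
\cM\approx s_0s_1s_2\,(W_0W_1W_2)^\gamma .
\end{equation}
The exact Bogoliubov amplitude satisfies \eqref{H} with $\gamma=0$ (Lemma \ref{amplitude}). Its usual approximation $\cM=|p_0||p_1||p_2|$ corresponds to $\gamma=1/2$. The collisions preserve energy and momentum, but not the number of quasiparticles. The equilibria are
\begin{equation}\label{equil}
n_{\beta,u}(p)=\frac1{e^{E(p)}-1},\qquad E(p)=\beta\,(\omega(p)-u\cdot p),\qquad\beta>0,\quad|u|<1 .
\end{equation}
The bound $|u|<1$ is Landau's condition that the drift be slower than sound.

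Whether these equilibria are stable is a basic question about \eqref{eq}. To our knowledge it has remained open, and the available results concern reductions of the equation. Linearised homogeneous problems are studied in \cite{EPV,ET}. In \cite{ET}, Escobedo and Tran replace $\omega$ by $|p|$, which makes all collisions collinear, and obtain convergence in $L^2$ like $t^{-1/2}$. For the nonlinear homogeneous equation, the Cauchy problem is treated in \cite{AGT,ST} and lower bounds are proved in \cite{NT}, always for radial functions. Convergence to equilibrium is known for discrete versions \cite{CT}. The recent relaxation theorem of \cite{StT} concerns isotropic classical three wave equations, whose solutions tend locally to zero. The closest space dependent result is due to Arkeryd and Nouri \cite{AN}. Their model includes a Gross--Pitaevskii equation for the condensate, which ours does not. On the other hand, it has one space dimension, cylindrical symmetry and a quadratic dispersion law, and the small momenta are removed. This produces a spectral gap.

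More is known for four wave equations. Stability in the presence of a spectral gap is proved in \cite{BK} for pinned crystals and in \cite{EM} for isotropic Schr\"odinger waves. For the kinetic Fermi--Pasta--Ulam equation the collision frequency degenerates. There, stability was obtained by Germain, La and Menegaki \cite{GLM} in the homogeneous case, and very recently by Menegaki and Xiang \cite{MX} on the line. In both works the equilibrium is bounded and the initial perturbation vanishes at the degenerate momenta.

For \eqref{eq} the collision frequency vanishes like $|p|$ at the origin. So there is no spectral gap, as for classical gases with soft potentials \cite{Caf,UA}. In the classical case the degeneracy occurs where the Maxwellian is very small. Here it occurs where the equilibrium is infinite.

\subsection{The equation near an equilibrium}

A \emph{solution} of \eqref{eq} with initial data $f_0$ is a Borel function such that, for all $t\ge0$, $x\in\TT^3$ and $p\ne0$,
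\[
f(t,x+tv,p)=f_0(x,p)+\int_0^tQ(f)(\tau,x+\tau v,p)\,d\tau .
\]
The other transport equations below are understood in the same way. Given $a\in[0,2)$, we put
\begin{equation}\label{m}
\kappa=3-a\in(1,3],\qquad m(t,p)=\frac{s^{-a}}{(1+st)^4}+\frac{(1+t)^{1-\kappa}}{1+st}.
\end{equation}

\begin{proposition}\label{P1}
The functions \eqref{equil} are stationary solutions of \eqref{eq}. The map $(\beta,u)\mapsto\int(\omega,p)\,n_{\beta,u}\,dp\in\RR^4$ is a diffeomorphism of $(0,\infty)\times\{|u|<1\}$ onto an open set.
\end{proposition}

\begin{theorem}\label{T1}
Assume \eqref{H}. Let $\beta>0$, $|u|<1$, $0\le a<2$ and $1/2<\lambda<1$. There are $\varepsilon_0,C>0$ with the following properties. Let $0<\varepsilon\le\varepsilon_0$, and let $f_0\ge0$ be a Borel function with
\begin{equation}\label{data}
|f_0(x,p)-n_{\beta,u}(p)|\le\varepsilon\,s^{-1-a}e^{-\lambda E(p)} .
\end{equation}

(i) Equation \eqref{eq} has exactly one global solution with initial data $f_0$ such that, on each bounded time interval, $s^{1+a}e^{c\omega}f$ is bounded for some $c>0$. This solution is nonnegative and conserves $\iint(\omega,p)f\,dp\,dx$.

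(ii) There is a unique equilibrium $n_\infty=1/(e^{E_\infty}-1)$ of the form \eqref{equil} with the same total energy and momentum as $f_0$. For all $t,x,p$,
\begin{equation}\label{pointwise}
|f(t,x,p)-n_\infty(p)|\le C\varepsilon\,m(t,p)\,s^{-1}e^{-E_\infty(p)/2}.
\end{equation}
In particular, uniformly in $x$,
\begin{equation}\label{rates}
\int\omega\,|f-n_\infty|\,dp\le\frac{C\varepsilon}{(1+t)^{3-a}},\qquad\int|f-n_\infty|\,dp\le\frac{C\varepsilon}{(1+t)^{2-a}} .
\end{equation}

(iii) For every $\varepsilon\le\varepsilon_0$ there are such an $f_0$ and a $c>0$ for which the two integrals in \eqref{rates} are at least $ct^{-(3-a)}$ and $ct^{-(2-a)}$ respectively, for all $x$ and all large $t$.
\end{theorem}

\begin{remark}
The case $a=0$ covers relative perturbations that are small, with no continuity in $x$ or $p$. For $a>0$ the perturbation may be much larger than the equilibrium near $p=0$. The condition $a<2$ says exactly that the right hand side of \eqref{data} carries a finite number of quasiparticles.
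\end{remark}

\begin{remark}
Data that do not depend on $x$ give solutions of the homogeneous equation, without radial symmetry. We do not treat large data, the endpoint $|u|=1$, or the motion of the condensate.
\end{remark}

To prove the theorem we change the unknown. Let
\[
d\mu=\cM\,\delta(\omega_0-\omega_1-\omega_2)\,\delta(p_0-p_1-p_2)\,dp_0dp_1dp_2,
\]
and define the measures $D_p$ (decay, $p=q+q'$) and $A_p$ (absorption, $q'=p+q$) by
\begin{equation}\label{DA}
\int\Psi\,d\mu=\int dp\int\Psi(p,q,q')\,dD_p=\int dp\int\Psi(q',p,q)\,dA_p .
\end{equation}
They are computed in Section \ref{measures}. With $f_q=f(q)$,
\begin{equation}\label{Q}
Q(f)=\int\big[f_qf_{q'}-f(1+f_q+f_{q'})\big]dD_p+2\int\big[f_{q'}(1+f+f_q)-ff_q\big]dA_p .
\end{equation}
Fix $n=n_{\beta,u}$ and write
\[
f=n+wg,\qquad w=\sqrt{n(1+n)}=\frac1{2\sinh(E/2)} .
\]
On the resonant set $E_0=E_1+E_2$. Hence $n_1n_2(1+n_0)=n_0(1+n_1)(1+n_2)=w_0w_1w_2$, and
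\begin{equation}\label{ids}
1+n_1+n_2=\frac{w_1w_2}{w_0},\qquad n_1-n_0=\frac{w_0w_1}{w_2}.
\end{equation}
Equation \eqref{eq} then becomes
\begin{equation}\label{eqg}
\partial_tg+v\cdot\nabla_xg=Lg+\Gamma(g,g),\qquad L=-\nu+K,
\end{equation}
where $\Gamma(g,h)=\Gamma^+(g,h)-g\,b[h]$, $\nu=\Gamma^+(1,1)$, and
\begin{align*}
Kg&=2\int w_{q'}g_q\,dD_p+2\int(w_qg_{q'}-w_{q'}g_q)\,dA_p,\\
\Gamma^+(g,h)&=\frac1w\int w_qw_{q'}\,g_qh_{q'}\,dD_p+\frac2w\int w_qw_{q'}\,g_{q'}h_q\,dA_p,\\
b[h]&=2\int w_qh_q\,dD_p+2\int(w_qh_q-w_{q'}h_{q'})\,dA_p .
\end{align*}
We set
\[
\ell=3\gamma+2,\qquad\|g\|_a=\sup_{x,p}W^\ell s^a|g|,\qquad\cE(g)=\iint(\omega,p)\,wg\,dp\,dx .
\]
Theorem \ref{T1} will be deduced from the next result.

\begin{theorem}\label{T2}
Let $0\le a<2$, and let $(\beta,u)$ belong to a fixed compact subset of $(0,\infty)\times\{|u|<1\}$. There are $\varepsilon_1,C>0$, independent of $(\beta,u)$, such that if $\|g_0\|_a\le\varepsilon_1$ and $\cE(g_0)=0$, then \eqref{eqg} has a global solution with initial data $g_0$ and
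\[
|g(t,x,p)|\le C\|g_0\|_a\,W^{-\ell}m(t,p).
\]
\end{theorem}

The proof rests on the two ideas of \cite{ET}. The first is that compactness of $\nu^{-1/2}K\nu^{-1/2}$ gives coercivity in the norm weighted by $\nu$. The second is to use this coercivity above a threshold $\theta$, and to integrate the equation explicitly below it. We also borrow a corrected energy to handle the transport term \cite{Kaw,DMS}, as is done in \cite{MX}, and the passage from $L^2$ to $L^\infty$ by iteration of Duhamel's formula \cite{Vid,Guo}.

Two difficulties are particular to \eqref{eqg}. First, $K$ integrates over surfaces and has no kernel, so we have to follow two successive collisions. Second, our bound for the nonlinear damping rate $b[g]$ does not vanish at $p=0$, although $\nu$ does. We therefore need $b[g]$ to decay integrably in time at that point, and $g$ need not even belong to $L^2$. We obtain the exact rate $t^{-\kappa}$ by keeping $\theta$ fixed and treating the momenta below $\theta$ as a small source for the others.

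Section \ref{S2} contains the coercivity of $L$. Section \ref{S3} deals with existence for the linear problem, and with uniqueness and positivity for the nonlinear one. The decay estimate is in Section \ref{S4}, and the results above are proved in Section \ref{S5}. The estimates on $\mu$, $\nu$, $K$, $m$ and $\Gamma$ are collected in the Appendix.

\section{Properties of the operator $L$}\label{S2}

In Sections \ref{S2}, \ref{S3}, \ref{S4} and \ref{S6}, all constants are uniform for $(\beta,u)$ in a compact set. We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and norm of $L^2(\RR^3)$, and put $\|g\|_\nu=\|\nu^{1/2}g\|$, $\|g\|_{1/\nu}=\|\nu^{-1/2}g\|$. For an energy $y>0$ we write $s_y=\min\{y,1\}$ and $W_y=1+y$. Let $\mathcal A^\pm h(p,y)$ be the mean of $h$ over the circle
\[
C^\pm(p,y)=\{q:\ \omega(q)=y,\ \omega(p\pm q)=|\omega(p)\pm y|\}.
\]
For a small $c_1>0$ we define
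\[
\cK h(p)=\int_0^\infty s_y^2\,e^{-c_1|\omega-y|}\,(\mathcal A^+h+\mathcal A^-h)(p,y)\,dy .
\]
Let $|K|$ be the operator $K$ with its minus sign replaced by a plus sign. Lemma \ref{nuK} states that, for $g\ge0$,
\begin{gather}
\nu\approx sN,\qquad\text{where } N=W^{3\gamma+1/2},\label{nu}\\
W^j|K|g\le C\,\frac NW\,\cK(W^jg),\qquad j=0,\ell.\label{K}
\end{gather}
For $0<\delta<1$ we write
\[
\cC=\{\delta\le\omega\le1/\delta\},\qquad\Pi h=\cK(\one_\cC h)=\int h(q)\,\Pi(p,dq).
\]
Finally, $\cN=w\,\mathrm{span}\{\omega,p^1,p^2,p^3\}$, where $p^i$ are the components of $p$, and $\PP$ is the orthogonal projection of $L^2$ onto $\cN$. The elements of $\cN$ are bounded and decay exponentially. They belong to $L^2(\nu)\cap L^2(1/\nu)$, so $\PP$ is bounded on $L^2(\nu)$.

\begin{lemma}\label{form}
For real $g,h\in L^2(\nu)$,
\begin{equation}\label{dirichlet}
\langle-Lg,h\rangle=\int w_0w_1w_2\Big(\frac{g_0}{w_0}-\frac{g_1}{w_1}-\frac{g_2}{w_2}\Big)\Big(\frac{h_0}{w_0}-\frac{h_1}{w_1}-\frac{h_2}{w_2}\Big)d\mu,
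\end{equation}
and $\|Lg\|_{1/\nu}\le3\|g\|_\nu$.
\end{lemma}
\begin{proof}
Expand the product and use \eqref{DA}. The three diagonal terms add up to $\langle\nu g,h\rangle$ and the other six to $-\langle Kg,h\rangle$. By the Cauchy--Schwarz inequality all the terms converge absolutely, and the integral is at most $3\|g\|_\nu\|h\|_\nu$.
\end{proof}

\begin{lemma}\label{kernel}
A function $g\in L^2(\nu)$ satisfies $\langle Lg,g\rangle=0$ if and only if $g\in\cN$.
\end{lemma}
\begin{proof}
By \eqref{dirichlet}, $L$ vanishes on $\cN$. Conversely, if $\langle Lg,g\rangle=0$, then $\varphi=g/w$ satisfies $\varphi_0=\varphi_1+\varphi_2$ $\mu$-a.e. Regard $\varphi$ as a function of the energy and the direction. For $y_1,y_2>0$ and $y_0=y_1+y_2$, let $r_0e_0=r_1e_1+r_2e_2$, $|e_i|=1$, be a resonant triangle with these energies. By Section \ref{measures} it is nondegenerate and, for a.e. $(y_1,y_2)$ and a.e. rotation $O$,
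\[
\varphi(y_0,Oe_0)=\varphi(y_1,Oe_1)+\varphi(y_2,Oe_2).
\]
Let $Y$ be a spherical harmonic of degree $j$, and let $\alpha(y)$ be the mean of $\varphi(y,\cdot)Y$ over the sphere. We multiply by $Y(Oe)$, where $|e|=1$, and average in $O$. The mean of $Y$ over the circle $\{\sigma':\sigma'\cdot\sigma=c\}$ is $P_j(c)Y(\sigma)$, where $P_j$ is the Legendre polynomial. Hence
\begin{equation}\label{leg}
\alpha(y_0)P_j(e\cdot e_0)=\alpha(y_1)P_j(e\cdot e_1)+\alpha(y_2)P_j(e\cdot e_2)\qquad\text{for all }e .
\end{equation}
If $j=0$, this is Cauchy's equation for a locally integrable function, and $\alpha$ is proportional to the energy. If $j=1$, the independence of $e_1,e_2$ gives $\alpha(y_1)/r_1=\alpha(y_2)/r_2$, and $\alpha$ is proportional to $|p|$.

If $j\ge2$, take $e$ in the plane of the triangle, and let $\phi,\phi_i$ be the polar angles of $e,e_i$. We have $P_j(\cos\phi)=\sum_{k=0}^jc_ke^{i(j-2k)\phi}$ with all $c_k>0$. The terms $k=0,1,2$ of \eqref{leg} form a Vandermonde system in the three distinct numbers $e^{2i\phi_0},e^{2i\phi_1},e^{2i\phi_2}$. Thus $\alpha=0$. It follows that $\varphi$ is a combination of $\omega$ and the $p^i$.
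\end{proof}

\begin{lemma}\label{compact}
The self-adjoint operator $B=\nu^{-1/2}K\nu^{-1/2}$ is compact on $L^2$. It depends continuously on $(\beta,u)$ in operator norm.
\end{lemma}
\begin{proof}
Let $|B|=\nu^{-1/2}|K|\nu^{-1/2}$, which is also symmetric, and let $\chi=\nu^{1/2}/s$. By \eqref{nu} and \eqref{K}, for every radial set $\Omega$,
\[
|B|(\one_\Omega\chi)\le C\chi\,W^{-1}\int_{y\in\omega(\Omega)}s_y\,e^{-c_1|\omega-y|}\,dy .
\]
Since $W^{-1}\le(1+|\omega-y|)/W_y$, we get $|B|\chi\le C\chi$ and $|B|(\one_{\cC^c}\chi)\le C\delta\chi$. Schur's test gives $\|B\one_{\cC^c}\|\le C\sqrt\delta$. So $B_\delta=\one_\cC B\one_\cC$ satisfies $\|B-B_\delta\|\le C\sqrt\delta$, and it suffices to prove both claims for $B_\delta$.

The operator $B_\delta^2$ is given by measures dominated by $C_\delta\Pi^2(p,dq)$, $p\in\cC$. By Lemma \ref{two}, these measures have a density $k(p,q)$ on $\cC\times\cC$, which is symmetric. Moreover $\int_\Omega|k(p,q)|\,dq\to0$ as $|\Omega|\to0$, uniformly in $p$. The set $\{q:|k(p,q)|>M\}$ has measure at most $C_\delta/M$. By Schur's test, the operator with kernel $k\one_{|k|>M}$ tends to zero in norm as $M\to\infty$. The kernel $k\one_{|k|\le M}$ is Hilbert--Schmidt. Thus $B_\delta^2$ is compact, and so is the self-adjoint operator $B_\delta$.

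Finally, $|\partial_{\beta,u}w|\le CWw$. The proof of Lemma \ref{nuK} then gives $|\partial_{\beta,u}\nu|\le C_\delta$ on $\cC$ and $|(\partial_{\beta,u}B_\delta)g|\le C_\delta\one_\cC\Pi|g|$. By Schur's test, $B_\delta$ is locally Lipschitz in $(\beta,u)$.
\end{proof}

\begin{lemma}\label{coercive}
There is $c_*>0$ such that $\langle-Lg,g\rangle\ge c_*\|g-\PP g\|_\nu^2$ for all $g\in L^2(\nu)$.
\end{lemma}
\begin{proof}
We have $\langle-Lg,g\rangle=\langle(I-B)\nu^{1/2}g,\nu^{1/2}g\rangle$. By Lemmas \ref{form} and \ref{kernel}, $I-B\ge0$, and its kernel is the four dimensional space $\nu^{1/2}\cN$. By Lemma \ref{compact}, the fifth min-max value of $I-B$ is positive and continuous in $(\beta,u)$. Hence $\langle-Lg,g\rangle\ge c\min_{h\in\cN}\|g-h\|_\nu^2$. Since $g-\PP g=(I-\PP)(g-h)$ and $\PP$ is bounded on $L^2(\nu)$, the lemma follows.
\end{proof}

\section{Existence and uniqueness of solutions}\label{S3}

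We call $g$ \emph{locally bounded} if $\|g(t)\|_a$ is bounded on bounded time intervals. By \eqref{K}, and by Lemma \ref{Gamma} at $t=0$,
\begin{equation}\label{crude}
W^\ell s^a|K||g|\le C\frac NW\|g\|_a,\quad W^\ell s^a|\Gamma^+(g,h)|\le C\frac NW\|g\|_a\|h\|_a,\quad|b[h]|\le C\frac NW\|h\|_a .
\end{equation}
By \eqref{nu}, $\nu\ge cN-C$. The factor $1/W$ in \eqref{crude} is useful because, for all $c,C>0$,
\begin{equation}\label{small}
\lim_{\Lambda\to\infty}\ \sup_p\ \frac NW\int_0^\infty e^{-(cN-C+\Lambda)\tau}\,d\tau=0 .
\end{equation}

Let $f=n+wg$ with $\|g\|_a<\infty$. Since $a<2$ and $n/w=e^{-E/2}$, these estimates show that each term of \eqref{Q} is absolutely integrable against $(1+\omega)\,dp$. So \eqref{DA} gives $\int(\omega,p)Q(f)\,dp=0$. Separating the powers of $g$,
\begin{equation}\label{cons}
\cE(Lg)=\cE(\Gamma(g,g))=0 .
\end{equation}

\begin{proposition}\label{linear}
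Suppose that $\|g_0\|_a<\infty$ and $|S|\le CNW^{-\ell}s^{-a}$. The problem
\begin{equation}\label{lin}
\partial_tg+v\cdot\nabla_xg=Lg+S,\qquad g(0)=g_0,
\end{equation}
has a unique locally bounded solution. If $\cE(S(t))=0$ for all $t$, then $\cE(g(t))=\cE(g_0)$.
\end{proposition}
\begin{proof}
The problem is equivalent to
\begin{equation}\label{duhamel}
g(t,x,p)=e^{-\nu t}g_0(x-tv,p)+\int_0^te^{-\nu\tau}(Kg+S)(t-\tau,x-\tau v,p)\,d\tau .
\end{equation}
The terms with $g_0$ and $S$ are locally bounded. By \eqref{crude} and \eqref{small}, the term with $K$ is a contraction for the norm $\sup_{t\le t_*}e^{-\Lambda t}\|g(t)\|_a$ when $\Lambda$ is large. For the last statement, integrate the equation against $(\omega,p)w\,dp\,dx$ and use \eqref{cons}.
\end{proof}

\begin{proposition}\label{unique}
On any time interval $[0,t_*]$, equation \eqref{eqg} has at most one locally bounded solution with given initial data, of any size. Such a solution conserves $\cE(g)$. If $f=n+wg$ is nonnegative at $t=0$, it remains nonnegative.
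\end{proposition}
\begin{proof}
The difference $h$ of two solutions $g,\tilde g$ satisfies \eqref{duhamel} with zero data and $S=\Gamma(h,g)+\Gamma(\tilde g,h)$. By \eqref{crude} and \eqref{small}, $X=\sup_te^{-\Lambda t}\|h(t)\|_a$ satisfies $X\le X/2$ for large $\Lambda$. So $h=0$. Conservation follows from \eqref{cons}.

For positivity, we write \eqref{Q} as $Q(f)=Q^+(f)-(\nu+b[g])f$, where
\[
Q^+(f)=\int f_qf_{q'}\,dD_p+2\int f_{q'}(1+f_q)\,dA_p .
\]
By \eqref{crude}, $\nu+b[g]\ge cN-C$. The functions $\psi=\max\{-f,0\}/w$ and $\chi=|f|/w$ are locally bounded. By \eqref{ids}, $w_{q'}/w\le w_q$ on the support of $A_p$. Therefore
\[
-Q^+(f)/w\le\Gamma^+(\psi,\chi)+\Gamma^+(\chi,\psi)+|K|\psi\le C\frac NW\,W^{-\ell}s^{-a}\|\psi(t)\|_a .
\]
We integrate along characteristics and use $f(0)\ge0$. As before, \eqref{small} gives $\psi=0$.
\end{proof}

\section{Rate of decay}\label{S4}

This section proves the decay of the solutions of \eqref{lin}. We allow sources of the size of
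\[
\Sigma(t,p)=\frac NW\big(s+(1+t)^{-\kappa}\big)\,m(t,p),
\]
since this is the size of the nonlinear term (Lemma \ref{Gamma}). We begin with the energies above a threshold $\theta$. The norm of $L^2(\TT^3\times\RR^3)$ is denoted by $\|\cdot\|_2$.

\begin{lemma}\label{hypo}
Let $0<\theta<1$. Let $G$ and $R$ vanish for $\omega<\theta$, and let $W^\ell G$ and $W^\ell R/N$ be bounded on bounded time intervals. If
\[
\partial_tG+v\cdot\nabla_xG=\one_{\omega\ge\theta}LG+R,
\]
then, with $c,C>0$ independent of $\theta$,
\[
\|G(t)\|_2^2\le Ce^{-c\theta t}\|G(0)\|_2^2+C\int_0^te^{-c\theta(t-\tau)}\big(\|\nu^{-1/2}R(\tau)\|_2^2+|\cE(G(\tau))|^2\big)d\tau .
\]
\end{lemma}
\begin{proof}
We work with one Fourier mode $k\in\mathbb Z^3$ in $x$, and keep the letters $G,R$. Then
\[
\partial_tG=-i(k\cdot v)G+F,\qquad F=\one_{\omega\ge\theta}LG+R .
\]
By the choice of $\ell$, every term is locally bounded in time with values in $L^2$. Put $G^\perp=G-\PP G$. Lemmas \ref{form} and \ref{coercive} give
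\begin{gather}
\|F\|_{1/\nu}\le3\|G^\perp\|_\nu+\|R\|_{1/\nu},\nonumber\\
\frac d{dt}\|G\|^2\le-2c_*\|G^\perp\|_\nu^2+2\|R\|_{1/\nu}\|G\|_\nu .\label{en}
\end{gather}
We also have $\|G\|_\nu^2\le2\|G^\perp\|_\nu^2+C\|\PP G\|^2$.

For $k\ne0$, let $e=k/|k|$ and $Z=(I-\PP)(e\cdot v)\PP$. We claim that $Z$ is injective on $\cN$. Suppose that $(e\cdot v)(\alpha\omega+\xi\cdot p)=\alpha'\omega+\xi'\cdot p$. Since $\omega v=(1+2|p|^2)p$, the odd part of this identity gives $\alpha=0$. The even part is $(e\cdot v)(\xi\cdot p)=\alpha'\omega$. Taking $p\perp e$ gives $\alpha'=0$, and then $\xi=0$. By continuity in $(e,\beta,u)$, we obtain $\|ZG\|\ge c\|\PP G\|$.

Let $I=|k|^{-1}\mathrm{Re}\langle G,iZG\rangle$, so that $|I|\le C\|G\|^2$. The range of $Z$ is orthogonal to $\cN$. Hence $\langle(e\cdot v)\PP G,ZG\rangle=\|ZG\|^2$, and
\begin{align*}
\frac{dI}{dt}={}&-\|ZG\|^2-\mathrm{Re}\langle(e\cdot v)G^\perp,ZG\rangle+\mathrm{Re}\langle G^\perp,Z(e\cdot v)G\rangle\\
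&+|k|^{-1}\mathrm{Re}\big(\langle F,iZG\rangle+\langle G^\perp,iZF\rangle\big).
\end{align*}
The functions in $\cN$ and in the range of $Z$, and their products with $v$, belong to $L^2(\nu)\cap L^2(1/\nu)$. The last three terms are therefore at most $C\|G\|_\nu(\|G^\perp\|_\nu+\|R\|_{1/\nu})$, and
\[
\frac{dI}{dt}\le-c\|G\|_\nu^2+C\|G^\perp\|_\nu^2+C\|R\|_{1/\nu}^2 .
\]
We add a small multiple of this to \eqref{en}. This gives a quantity $\mathcal H\approx\|G\|^2$ with
\[
\frac{d\mathcal H}{dt}+c\|G\|_\nu^2\le C\|R\|_{1/\nu}^2 .
\]
For $k=0$, \eqref{en} gives the same inequality for $\mathcal H=\|G\|^2$, with the extra term $C\|\PP G\|^2\le C|\cE(G)|^2$ on the right. Finally, $\|G\|_\nu^2\ge c\theta\|G\|^2$ by \eqref{nu}. We integrate in time and sum over $k$.
\end{proof}

\begin{proposition}\label{decay}
Suppose that $\|g_0\|_a\le1$, $|S|\le W^{-\ell}\Sigma$, and $\cE(g_0)=\cE(S(t))=0$ for all $t$. Then the solution of \eqref{lin} satisfies $|g|\le CW^{-\ell}m$.
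\end{proposition}
\begin{proof}
Let $h=W^\ell|g|$ and $H=\cK h$. By \eqref{duhamel}, \eqref{nu}, \eqref{K} and Lemma \ref{lemm},
\begin{equation}\label{h}
h\le Cm+\cS H,\qquad\cS H(t,x,p)=C_0\frac NW\int_0^te^{-c_0sN\tau}H(t-\tau,x-\tau v,p)\,d\tau,
\end{equation}
for some $c_0,C_0>0$. It suffices to prove $H\le C(1+t)^{-\kappa}$, because \eqref{m3} and \eqref{m4} then give $\cS H\le Cm$.

We will choose, in this order, small numbers $\delta$, $\eta$, $\theta\le\delta$, and a large number $T$. Fix $t_*<\infty$, consider only times $t\le t_*$, and put
\[
\varrho(t)=(T+t)^{-\kappa},\qquad J=\sup_{t\le t_*,\,x,\,p}H/\varrho .
\]
The number $J$ is finite because $g$ is locally bounded. Constants $C$ do not depend on the four parameters, and $C_\delta$, $C_{\delta,\eta}$ depend only on the ones indicated. Constants $C_*$ may depend on all four. None of them depends on $t_*$.

\emph{Step 1: low frequencies.} The function $\cS\varrho$ depends only on $t$ and the energy. For $\sigma\in\{\delta,\theta\}$ and $T$ large,
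\begin{equation}\label{Srho}
\cS\varrho\le\frac{C\varrho}{sW}\quad\text{on }\{\omega\ge\sigma\},\qquad\int_0^\sigma y^2\,\cS\varrho(t,y)\,dy\le C\sigma^2\varrho(t).
\end{equation}
The first bound follows from \eqref{r1} once $6/T\le c_0\sigma$. For the second, apply \eqref{r2} to $k(\tau)=\int_0^\sigma y^2e^{-c_0y\tau}dy$. This function is at most $C(1+\tau)^{-3}$, and its integral is $\sigma^2/(2c_0)$.

By \eqref{h}, $h\le\bar h:=Cm+J\cS\varrho$. Using also \eqref{m1} and \eqref{m2},
\begin{gather}
\Lambda(t):=\int_0^\theta y^2\,\bar h(t,y)\,dy\le(C_*+C\theta^2J)\varrho(t),\label{low}\\
h\le(C_*+C_\delta J)\varrho\quad\text{on }\cC,\qquad\cK(\one_{\cC^c}h)\le(C_*+C\delta J)\varrho .\label{out}
\end{gather}

\emph{Step 2: the $L^2$ norm above $\theta$.} The function $G=\one_{\omega\ge\theta}\,g$ satisfies the hypotheses of Lemma \ref{hypo} with
\[
R=\one_{\omega\ge\theta}\big(K(\one_{\omega<\theta}\,g)+S\big).
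\]
By \eqref{K} and \eqref{m1}, $|R|\le NW^{-1-\ell}(C\Lambda+C_*\varrho)$. The function $NW^{-1-\ell}$ belongs to $L^2(1/\nu)$. Since $\cE(g)=0$ and $\omega w\le C$, we also have $|\cE(G)|=|\cE(\one_{\omega<\theta}\,g)|\le C\Lambda$. For large $T$, \eqref{r1} gives $\int_0^te^{-c\theta\tau}\varrho(t-\tau)^2d\tau\le C\theta^{-1}\varrho(t)^2$. Lemma \ref{hypo} and \eqref{low} then yield
\begin{equation}\label{L2}
\|G(t)\|_2\le(C_*+C\theta^{3/2}J)\varrho(t).
\end{equation}

\emph{Step 3: iteration.} By \eqref{out}, \eqref{h} and \eqref{m2},
\[
H\le(C_*+C\delta J)\varrho+\Pi h,\qquad\Pi h\le C_*\varrho+\Pi\cS H .
\]
By \eqref{Srho}, $\Pi\cS\varrho\le C\varrho$, with $C$ independent of $\delta$. All these operators preserve order, so
\begin{equation}\label{iter}
H\le(C_*+C\delta J)\varrho+X,\qquad X=(\Pi\cS)^7\,\Pi h .
\end{equation}
Write $v_i=v(q_i)$ and $|\tau|=\tau_1+\dots+\tau_7$. Then
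\begin{multline*}
X(t,x,p)\le C_\delta\int\Pi(p,dq_1)\Pi(q_1,dq_2)\cdots\Pi(q_7,dq_8)\\
\times\int_{\tau_i>0,\ |\tau|<t}e^{-c_0\delta|\tau|}\,h\Big(t-|\tau|,\ x-\sum_{i=1}^7\tau_iv_i,\ q_8\Big)\,d\tau .
\end{multline*}
The measures $\Pi(p,\cdot)$ have uniformly bounded mass. By \eqref{out} and \eqref{r1}, the integrand is at most $(C_*+C_\delta J)\varrho(t)e^{-c_0\delta|\tau|/2}$. We split the integral into three parts.

(a) The part $|\tau|>U$ is at most $(C_*+\eta J)\varrho(t)$, if $U=U(\delta,\eta)$ is large.

(b) Let $\Delta=|\det(v_3-v_1,v_5-v_1,v_7-v_1)|$. It is the product of the distances from $v_3$ to $v_1$, from $v_5$ to the line through $v_1,v_3$, and from $v_7$ to the plane through $v_1,v_3,v_5$. So if $\Delta<\zeta^3$, then for some $i\in\{3,5,7\}$ the point $v_i$ is within $\zeta$ of a plane determined by $q_1,\dots,q_{i-2}$. The map $v$ is a diffeomorphism of $\RR^3\setminus\{0\}$ onto $\{|v|>1\}$. Hence this condition confines $q_i$ to a subset of $\cC$ of measure at most $C_\delta\zeta$. By Lemma \ref{two}, the mass of that subset for $\Pi^2(q_{i-2},\cdot)$ tends to zero with $\zeta$, uniformly. Thus the part $\Delta<\zeta^3$ is at most $(C_*+\eta J)\varrho(t)$, if $\zeta=\zeta(\delta,\eta)$ is small.

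(c) In the remaining part, fix all the $q_i$ and $\tau_2,\tau_4,\tau_6$. The affine map
\[
(\tau_1,\tau_3,\tau_5,\tau_7)\mapsto(t',x')=\Big(t-|\tau|,\ x-\sum\tau_iv_i\Big)\in\RR\times\RR^3
\]
has Jacobian $\Delta\ge\zeta^3$. The point $x'$ stays in a ball of radius $C_\delta U$, which covers $\TT^3$ a bounded number of times. This part is therefore at most $C_{\delta,\eta}\,\Pi^8\Phi(p)$, where
\[
\Phi(q)=\int_{\max\{t-U,0\}}^t\int_{\TT^3}h(t',x',q)\,dx'dt' .
\]
If $T\ge U$, then $\varrho(t')\le8\varrho(t)$ in this integral. Since $\cC\subset\{\omega\ge\theta\}$, \eqref{out} and \eqref{L2} give
\[
\sup_\cC\Phi\le(C_*+C_{\delta,\eta}J)\varrho(t),\qquad\int_\cC\Phi\,dq\le(C_*+C_{\delta,\eta}\theta^{3/2}J)\varrho(t).
\]
We apply Lemma \ref{two} to the last two factors $\Pi$, with $\epsilon$ small in terms of $\delta$ and $\eta$. This bounds the part (c) by $(C_*+\eta J+C_{\delta,\eta}\theta^{3/2}J)\varrho(t)$.

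\emph{Step 4: conclusion.} Inserting (a), (b), (c) in \eqref{iter}, we obtain
\[
J\le C_*+\big(C\delta+3\eta+C_{\delta,\eta}\theta^{3/2}\big)J .
\]
We choose $\delta$, then $\eta$, then $\theta$, so that the bracket is at most $1/2$. We then take $T$ as large as the previous steps require. This gives $J\le2C_*$ for every $t_*$, and so $H\le C_*(1+t)^{-\kappa}$.
\end{proof}

\section{Proofs of Proposition \ref{P1} and Theorems \ref{T1} and \ref{T2}}\label{S5}

\begin{proof}[Proof of Proposition \ref{P1}]
The identity $n_1n_2(1+n_0)=n_0(1+n_1)(1+n_2)$ gives $Q(n)=0$. Write $E=\xi\cdot(\omega,p)$, where $\xi=(\beta,-\beta u)$ runs over an open convex cone. The energy and momentum of $n$ form the gradient of $\xi\mapsto\int\log(1-e^{-E})\,dp$. The Hessian of this function is minus the Gram matrix of $w\omega,wp^1,wp^2,wp^3$, and so it is negative definite. The gradient is therefore injective and a local diffeomorphism.
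\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Consider the Banach space of Borel functions with finite norm $|||g|||=\sup W^\ell|g|/m$. Let $\mathcal F(g)$ be the solution of \eqref{lin} with data $g_0$ and source $\Gamma(g,g)$. By Lemma \ref{Gamma}, $|\Gamma(g,h)|\le C|||g|||\,|||h|||\,W^{-\ell}\Sigma$. By \eqref{cons}, Proposition \ref{decay} applies, after normalisation, to $\mathcal F(g)$ and to $\mathcal F(g)-\mathcal F(h)$. It gives
\begin{gather*}
|||\mathcal F(g)|||\le C_1\big(\|g_0\|_a+|||g|||^2\big),\\
|||\mathcal F(g)-\mathcal F(h)|||\le C_1\big(|||g|||+|||h|||\big)|||g-h||| .
\end{gather*}
If $\|g_0\|_a$ is small, $\mathcal F$ is a contraction of the ball of radius $2C_1\|g_0\|_a$. Its fixed point is the required solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{data}, the mean energy and momentum of $f_0$ differ from those of $n_{\beta,u}$ by $O(\varepsilon)$. Proposition \ref{P1} gives a unique $n_\infty$, whose parameters are within $C\varepsilon$ of $(\beta,u)$. Hence $|E-E_\infty|\le C\varepsilon\omega$ and $|n_{\beta,u}-n_\infty|\le C\varepsilon s^{-1}We^{-E+C\varepsilon\omega}$. We take $n_\infty$ as the reference equilibrium, with weight $w_\infty$. Since $\lambda>1/2$, for small $\varepsilon$ the function $g_0=(f_0-n_\infty)/w_\infty$ satisfies $\|g_0\|_a\le C\varepsilon$ and $\cE(g_0)=0$.

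Theorem \ref{T2} gives a global solution satisfying \eqref{pointwise}, and \eqref{rates} follows from \eqref{m1} and \eqref{m2}. Positivity and conservation come from Proposition \ref{unique}. Two solutions in the class of (i) are, on a bounded time interval, locally bounded perturbations of $n_{\beta',0}$ when $\beta'$ is small. They coincide by Proposition \ref{unique}. This proves (i) and (ii).

For (iii), we take $n=n_{\beta,u}$ as the reference equilibrium. For small $\theta$ and $\varepsilon'$, let
\[
g_0=\varepsilon'\big(s^{-a}\one_{\omega<\theta}-\psi\big),
\]
where $\psi\in\one_{1\le\omega\le2}\,\cN$ is chosen so that $\cE(g_0)=0$. Then $|\psi|\le C\theta^{3-a}$. If $\varepsilon'$ is small, $f_0=n+wg_0$ is nonnegative and satisfies \eqref{data}, and $n_\infty=n$. Let $a'=(a+2)/2$. We have
\[
\|g_0\|_a\le C\varepsilon',\qquad\|g_0\|_{a'}\le C\varepsilon'\theta^{a'-a}.
\]
Theorem \ref{T2} applies with both exponents, and by uniqueness it gives the same solution. For $\omega\le1$, we estimate $Kg$ with the exponent $a'$ and $\Gamma(g,g)$ with the exponent $a$:
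\[
|Kg|\le C\varepsilon'\theta^{a'-a}(1+t)^{-(3-a')},\qquad|\Gamma(g,g)|\le C\varepsilon'^2s^{-a}\big(s+(1+t)^{-\kappa}\big).
\]
If $\omega\le1/t<\theta$, then $\nu t\le C$, and \eqref{duhamel} gives
\[
g(t,x,p)\ge\varepsilon's^{-a}\big(e^{-C}-C\theta^{a'-a}-C\varepsilon'\big)\ge c\,\varepsilon's^{-a},
\]
provided $\theta$ and $\varepsilon'$ are small. Since $w\approx1/s$ there, integration over $\{\omega\le1/t\}$ gives both lower bounds.
\end{proof}

\section{Appendix}\label{S6}

\subsection{The measures $D_p$ and $A_p$}\label{measures}

The modulus $r(y)$ of a momentum of energy $y$ is increasing and strictly concave, with $r(0)=0$. Hence
\[
\max\{r(y_1),r(y_2)\}<r(y_1+y_2)<r(y_1)+r(y_2).
\]
So every pair $y_1,y_2>0$ defines a nondegenerate resonant triangle, unique up to rotation. Moreover $r\approx s_yW_y^{1/2}$ and $r\,dr=\rho(y)\,dy$, where $\rho(y)=y/\sqrt{1+4y^2}\approx s_y$. In particular $dp\approx s^2W^{1/2}\,d\omega\,d\sigma$, where $d\sigma$ is the area on the unit sphere.

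Fix $p$ and let $q'=p\mp q$. Let $y,z$ be the energies of $q,q'$, and let $\phi$ be the azimuth of $q$ around $p$. In bipolar coordinates,
\[
dq=\frac{|q||q'|}{|p|}\,d|q|\,d|q'|\,d\phi=\frac{\rho(y)\rho(z)}{|p|}\,dy\,dz\,d\phi .
\]
By \eqref{H}, both $dD_p$ and $dA_p$ are therefore of the form
\begin{equation}\label{size}
\frac{\cM\rho(y)\rho(z)}{|p|}\,dy\,d\phi\approx W^{\gamma-1/2}\,s_y^2W_y^\gamma\,s_z^2W_z^\gamma\,dy\,d\phi .
\end{equation}
For $D_p$ we have $0<y<\omega$, $z=\omega-y$ and $q\in C^-(p,y)$. For $A_p$ we have $y>0$, $z=\omega+y$, $q\in C^+(p,y)$ and $q'\in C^-(p,z)$. It also follows that $\mu$ has the same null sets as $dy_1\,dy_2\,dO$, where $dO$ is the Haar measure on the rotations.

\begin{lemma}\label{amplitude}
The exact Bogoliubov transition probability satisfies \eqref{H} with $\gamma=0$.
\end{lemma}
\begin{proof}
Let $\sigma=|p|/\sqrt{1+|p|^2}\approx s$. The Bogoliubov coefficients satisfy $U\pm V=\sigma^{\mp1/2}$. Up to a constant, $\cM$ is the square of
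\[
(U_2-V_2)(U_0U_1+V_0V_1)+(U_1-V_1)(U_0U_2+V_0V_2)-(U_0-V_0)(U_1V_2+V_1U_2)
\]
(cf. \cite{E,NT}). This expression equals $(d+3\sigma_0\sigma_1\sigma_2)/(2\sqrt{\sigma_0\sigma_1\sigma_2})$, with $d=\sigma_1+\sigma_2-\sigma_0$. We must show that $0\le d\le C\sigma_0\sigma_1\sigma_2$. Since $\sigma=\omega(1-\sigma^2)$,
\[
d=\omega_1(\sigma_0^2-\sigma_1^2)+\omega_2(\sigma_0^2-\sigma_2^2)\ge0 .
\]
So $\sigma_0\le\sigma_1+\sigma_2$, and then $d\le2\sigma_0(\omega_1\sigma_2+\omega_2\sigma_1)$. This is enough if $\omega_0\le1$. If $\omega_0\ge1$ and, say, $\omega_2\ge\omega_1$, then $\sigma_0,\sigma_2\ge c$ and $d\le\sigma_1$.
\end{proof}

\subsection{The function $\nu$ and the operators $K$ and $\Pi$}

\begin{lemma}\label{nuK}
The estimates \eqref{nu} and \eqref{K} hold.
\end{lemma}
\begin{proof}
Since $|p|\le\omega$, we have $E\approx\omega$ and $w\approx e^{-E/2}/s$. Consequently
\begin{equation}\label{www}
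\frac{w_qw_{q'}}w\approx\frac s{s_ys_z}\quad\text{for }D_p,\qquad\frac{w_qw_{q'}}w\approx\frac{s\,e^{-E(q)}}{s_ys_z}\quad\text{for }A_p .
\end{equation}
By \eqref{size}, the contribution of $D_p$ to $\nu$ is comparable to $sW^{\gamma-1/2}\cdot s^3W^{2\gamma+1}$. That of $A_p$ is comparable to $sW^{\gamma-1/2}\cdot W^\gamma$. Their sum gives \eqref{nu}.

In each of the three terms of $K$, let $y$ now be the energy at which $g$ is evaluated. The coefficient is the value of $w$ at the third momentum, whose energy is $z=|\omega\pm y|\ge|\omega-y|$. By \eqref{size},
\[
|K|g\le CW^{\gamma-1/2}\sum_\pm\int_0^\infty s_y^2W_y^\gamma\,W_z^\gamma e^{-cz}\,\mathcal A^\pm g(p,y)\,dy .
\]
We use $W_y\le WW_z$ and $W\le W_yW_z$, and absorb the powers of $W_z$ in the exponential. Since $W^{2\gamma-1/2}\le N/W$, this gives \eqref{K} with $c_1=c/2$.
\end{proof}

\begin{lemma}\label{two}
For all $\delta\in(0,1)$ and $\epsilon>0$ there is $C_{\delta,\epsilon}$ such that, for all $p\in\cC$ and all Borel $\Phi\ge0$,
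\[
\Pi^2\Phi(p)\le\epsilon\sup_\cC\Phi+C_{\delta,\epsilon}\int_\cC\Phi\,dq .
\]
\end{lemma}
\begin{proof}
The quantity $\Pi^2\Phi(p)$ is at most a sum of four integrals of $\Phi(q_2)$. In each of them, $(y_1,y_2)\in[\delta,1/\delta]^2$ carries the Lebesgue measure, $q_1$ is uniform on $C^\pm(p,y_1)$, and $q_2$ is uniform on $C^\pm(q_1,y_2)$. Let $\vartheta_1,\vartheta_2$ be the opening angles of these two circles. Let $\phi$ be the azimuth of $q_2$ around $q_1$, measured from the plane of $p$ and $q_1$.

The set where $\min\{|y_1-\omega|,|y_2-y_1|,|\sin\phi|\}<\zeta$ has mass at most $C_\delta\zeta$. For small $\zeta$ it contributes at most $\epsilon\sup_\cC\Phi$. Outside this set, both triangles belong to a compact family of nondegenerate triangles, so $\sin\vartheta_1\sin\vartheta_2\ge c_{\delta,\zeta}$. The cosine of the angle between $p$ and $q_2$ is
\[
\cos\vartheta_1\cos\vartheta_2+\sin\vartheta_1\sin\vartheta_2\cos\phi .
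\]
For fixed $y_1,y_2$, it has density at most $1/(\pi c_{\delta,\zeta}\zeta)$ on $\{|\sin\phi|\ge\zeta\}$. The distribution of $q_2$ is invariant under rotations around $p$. So the direction of $q_2$ has a bounded density on the sphere. Integration in $y_1,y_2$ gives the second term.
\end{proof}

\subsection{The weights $m$ and $\varrho$ and the operator $\Gamma$}

We write $m(t,y)$ for the value of $m$ at energy $y$.

\begin{lemma}\label{lemm}
The function $m$ is nonincreasing in $y$, with $s_y^{-a}(1+s_yt)^{-4}\le m\le2s_y^{-a}$ and $m(t,y/2)\le Cm(t,y)$. For every $c_0>0$,
\begin{gather}
m\le C_\theta(1+t)^{-\kappa}\quad\text{for }y\ge\theta,\label{m1}\\
\cK m+\int_0^1y^2m\,dy\le C(1+t)^{-\kappa},\qquad\int_0^1y\,m\,dy\le C(1+t)^{1-\kappa},\label{m2}\\
(N/W)(1+t)^{-\kappa}\le C\Sigma,\label{m3}\\
\int_0^te^{-c_0sN(t-\tau)}\Sigma(\tau,p)\,d\tau\le Cm(t,p).\label{m4}
\end{gather}
\end{lemma}
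\begin{proof}
The first statements are immediate from \eqref{m}. The inequality $1+st\ge s(1+t)$ gives \eqref{m1}. It also bounds the second term of $m$ by $(1+t)^{-\kappa}/s$. Together with
\[
\int_0^1y^{j-a}(1+yt)^{-4}dy\le C(1+t)^{-(j+1-a)},\qquad j=1,2,
\]
this gives \eqref{m2}. If $st\le1$, then $m\ge1/16$. If $st\ge1$, then $sm\ge(1+t)^{-\kappa}/2$. This proves \eqref{m3}.

For \eqref{m4}, we first check that $e^{-c_0s(t-\tau)/2}m(\tau,p)\le Cm(t,p)$ for $0\le\tau\le t$. For the first term of $m$, use $1+st\le(1+s\tau)(1+s(t-\tau))$. For the second term the claim is clear if $\tau\ge t/2$. If $\tau\le t/2$, its contribution is at most $e^{-c_0st/4}\le C(1+st)^{-4}$. It remains to note that
\[
\int_0^te^{-c_0sN(t-\tau)/2}N\big(s+(1+\tau)^{-\kappa}\big)d\tau\le C .
\]
Indeed, either $s=1$, or $N\le C$ and we use $\kappa>1$.
\end{proof}

\begin{lemma}\label{Gamma}
If $|g|,|h|\le W^{-\ell}m(t,\cdot)$, then
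\[
|\Gamma^+(g,h)|\le C\frac NW\,sW^{-\ell}m,\qquad|b[h]|\le C\frac NW\big(s+(1+t)^{-\kappa}\big).
\]
In particular $|\Gamma(g,h)|\le CW^{-\ell}\Sigma$. The same bounds hold with absolute values inside all the integrals.
\end{lemma}
\begin{proof}
By \eqref{size} and \eqref{www}, the part of $\Gamma^+$ with $D_p$ is at most
\[
CsW^{\gamma-1/2}\int_0^\omega s_ys_z(W_yW_z)^{\gamma-\ell}m(t,y)m(t,z)\,dy .
\]
By symmetry we may restrict to $y\le\omega/2$, where $W_z\approx W$ and $m(t,z)\le Cm(t,\omega)$. The part with $A_p$ has the same integrand, with $z=\omega+y$, and there $W_z\ge W$ and $m(t,z)\le m(t,\omega)$. Both parts are thus bounded by
\[
CsW^{2\gamma-1/2-\ell}\,m(t,\omega)\int_0^\infty s_y^{1-a}W_y^{\gamma-\ell}\,dy .
\]
The integral converges because $a<2$ and $\ell-\gamma\ge2$.

In the two terms of $b[h]$ that contain $h_q$, we use $s_z\le s+s_y$ and $W_z\le WW_y$. In the term with $h_{q'}$, we use $s_y\le s_z$ and $W_y\le W_z$, and take $z$ as the variable of integration. We find
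\[
|b[h]|\le CW^{2\gamma-1/2}\int_0^\infty(s^2s_y+s_y^3)\,e^{-cy}\,m(t,y)\,dy .
\]
The bound now follows from \eqref{m1} and \eqref{m2}.
\end{proof}

\begin{lemma}
Let $\varrho(t)=(T+t)^{-\kappa}$ with $T\ge1$, and let $0\le k(\tau)\le M(1+\tau)^{-3}$. Then
\begin{gather}
\varrho(t-\tau)\le e^{3\tau/T}\varrho(t)\qquad\text{for }0\le\tau\le t,\label{r1}\\
\int_0^tk(\tau)\varrho(t-\tau)\,d\tau\le8\Big(\|k\|_{L^1}+\frac{MT^{1-\kappa}}{\kappa-1}\Big)\varrho(t).\label{r2}
\end{gather}
\end{lemma}
\begin{proof}
We have $\varrho(t-\tau)/\varrho(t)\le(1+\tau/T)^\kappa$, which gives \eqref{r1}. If $\tau\le(T+t)/2$, then $\varrho(t-\tau)\le8\varrho(t)$. Otherwise $k(\tau)\le8M(T+t)^{-3}\le8M\varrho(t)$, and we use $\int_0^\infty\varrho=T^{1-\kappa}/(\kappa-1)$.
\end{proof}

\end{document}
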